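# Closed quasiregularly elliptic manifolds are elliptic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Le Donne and Pankka proved that a closed manifold admitting a BLD map from $\mathbb R^n$ has virtually abelian fundamental group. We replace the BLD condition by one integral inequality with exponent $p>n$, a sharp range, and show that this inequality already produces a Lipschitz map from $\mathbb R^n$ of positive asymptotic degree. In particular, every closed quasiregularly elliptic manifold is elliptic in Gromov's sense. This answers a question of Manin and Prywes that goes back to Gromov. We also obtain a torsion obstruction, which shows that a closed quasiregularly elliptic $n$-manifold whose fundamental group is virtually $\mathbb Z^n$ is aspherical.

## 1. Introduction

Throughout, $M$ is a closed, connected, oriented Riemannian manifold of dimension $n\ge2$ with volume form $\omega$. It is called

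- *BLD-elliptic* if there is a branched cover $\mathbb R^n\to M$ of bounded length distortion;
- *quasiregularly elliptic* if there is a nonconstant continuous $f\in W^{1,n}_{\rm loc}(\mathbb R^n,M)$ with $|Df|^n\le KJ_f$ a.e. for some $K$;
- *elliptic* if there is a Lipschitz map $g:\mathbb R^n\to M$ with $\limsup_{R\to\infty}R^{-n}\int_{B(0,R)}g^*\omega>0$.

The first property implies each of the other two.

### Previous results

Le Donne and Pankka [LDP] proved that $\pi_1(M)$ is virtually abelian if $M$ is BLD-elliptic. The best results since known are the following.

- If $M$ is quasiregularly elliptic or elliptic, then $\pi_1(M)$ has polynomial growth of order at most $n$ (Varopoulos [VSC, X.5.1] and Gromov [G2, 2.42], respectively).
- In both cases the ring $H^*(M;\mathbb R)$ embeds in $\Lambda^*\mathbb R^n$ (Heikkilä–Pankka [HP], refining Prywes [P], and Berdnikov–Guth–Manin [BGM], respectively; see [HK] for an extension).
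- From these results, Manin and Prywes [MP] deduced that $\pi_1(M)$ is virtually abelian in both cases.
- If $M$ is elliptic and $\pi_1(M)$ is virtually $\mathbb Z^n$, then $M$ is aspherical [G2, 2.45]. The quasiregular analogue was stated in [LP]. As reported in [MP], that argument shows only that the universal cover is rationally acyclic.

Gromov [G2, §§2.E, 6.D] suggested that the two kinds of ellipticity are related. Manin and Prywes [MP, §1] ask whether every closed quasiregularly elliptic manifold is elliptic, and they show that this fails for open manifolds.

### New results

Let $Q=[-1,1]^n$ and $n\le p<\infty$. Call $M$ **$p$-elliptic** if there are $c>0$ and continuous maps $f_i\in W^{1,p}(Q,M)$ with
$$\|Df_i\|_{L^p(Q)}\to\infty,\qquad \int_Q f_i^*\omega\ge c\,\|Df_i\|_{L^p(Q)}^n .$$
No pointwise bound, sign condition or boundary condition is imposed. Since $Q$ is bilipschitz equivalent to a ball, elliptic manifolds are $p$-elliptic for every $p$.

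**Theorem A.** *Suppose that $M$ is quasiregularly elliptic, or that $M$ is $p$-elliptic for some $p>n$. Then:*

1. *$M$ is elliptic.*
2. *$\pi_1(M)$ is virtually $\mathbb Z^d$ for some $d\le n$.*
3. *Let $X$ be a closed connected smooth $j$-manifold with $\pi_1(X)$ virtually $\mathbb Z^j$. If some map $M\to X$ sends $\pi_1(M)$ onto a finite-index subgroup, then $X$ is aspherical. In particular, $M$ is aspherical if $d=n$.*

Part 1 is the main result, and it answers the question above. Part 2 follows from part 1 and [MP]; there only the Sobolev hypothesis is new. We do not address whether elliptic manifolds are quasiregularly elliptic.

Part 3 establishes the asphericity statement of [LP], and it goes beyond the results listed above even for BLD maps. Let $\Sigma=SU(3)/SO(3)$, a simply connected rational homology $5$-sphere with $H_2(\Sigma)=\mathbb Z/2$. Then $T^5\#\Sigma$ is not aspherical, so $(T^5\#\Sigma)\times S^2$ is not elliptic in any of the three senses. Yet each of its finite covers has the fundamental group and real cohomology ring of $T^5\times S^2$.

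The range $p>n$ is sharp. For a closed oriented hyperbolic manifold, the covering map from the Poincaré ball is conformal. Its restrictions to the balls $B(0,1-1/i)$ show that the manifold is $n$-elliptic. Thus parts 1 and 2 fail for $p=n$.

The analytic core of the paper is the following theorem.

**Theorem B.** *For $p>n$ there is a constant $C=C(n,p)$ such that, for every closed Riemannian manifold $N$, every Lipschitz map $f:Q\to N$ is homotopic rel $\partial Q$ to a map $g$ with*
$$\operatorname{Lip}g\le C\big(\|Df\|_{L^p(Q)}+\operatorname{Lip}(f|_{\partial Q})\big).$$

The proof has three stages. We first control $f$ outside a family of small balls, using maximal-function truncation as in Acerbi–Fusco and averaging over skeleta as in Federer–Fleming and White. We then magnify all these balls simultaneously, which makes the derivative inside them small on average. Finally we repeat the construction inside each ball. The magnification, Lemma 2, is the main new step. It uses the convex partitions of [AHA] and Moreau's proximal map [Mo].

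## 2. The inductive statement

In Sections 2–5, fix $p$ and an integer $k$ with $1\le k<p$. Put $Q=[-1,1]^k$ and $I=[0,1]$, and embed $N$ isometrically in a Euclidean space. Dilates of balls and cubes are concentric. Constants $c,C$ depend only on $k$ and $p$.

For a Lipschitz map we write
$$|Df|(x)=\limsup_{y\to x}\frac{|f(y)-f(x)|}{|y-x|}.$$
This Borel function agrees a.e. with the operator norm of the differential, and $|D(f\circ\phi)|\le(|Df|\circ\phi)|D\phi|$ holds everywhere. We write
$$\langle u\rangle_E=\Big(\frac1{|E|}\int_E|u|^p\Big)^{1/p},$$
using the measure of the dimension of $E$.

A Lipschitz map $f:4Q\to N$ is **$\lambda$-admissible** if $|Df|\le\lambda$ off $Q$ and $\langle Df\rangle_Q\le\lambda$. A **deformation** of $f$ is a Lipschitz homotopy $H:4Q\times I\to N$ rel $\partial(4Q)$ with $H_0=f$. Its **cost** is
$$\max\{\operatorname{Lip}H_1,\ \langle DH\rangle_{4Q\times I}\}.$$

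**Proposition $P(k)$.** *There is $A=A(k,p)$ such that, for all $N$ and $\lambda>0$, every $\lambda$-admissible map has a deformation of cost at most $A\lambda$.*

The *radial extension* of a map $f$ on $Q$ is $\bar f(x)=f(x/\max\{1,|x|_\infty\})$. Theorem B follows by applying $P(n)$ to $\bar f$ and setting $g(x)=H_1(4x)$, since the maps $\bar f(s\,\cdot)$, $1\le s\le4$, form a homotopy rel $\partial Q$.

**Lemma 1.** *There are $C_0=C_0(k,p)\ge1$ and $\lambda_0=\lambda_0(k,p,N)>0$ such that, for $\lambda\le\lambda_0$, every $\lambda$-admissible map has a deformation of cost at most $C_0\lambda$.*

*Proof.* Morrey's inequality gives $|f-f(0)|\le C\lambda$ on $4Q$. The nearest-point projection $\Pi$ onto $N$ satisfies $|D\Pi|\le2$ near $N$. Let $\chi$ be a cutoff equal to $1$ on $Q$ and $0$ off $2Q$. For small $\lambda$ we can set $H_t=\Pi(f+t\chi(f(0)-f))$. Then $|DH|\le C(|Df|+\lambda)$, and $H_1$ is constant on $Q$. ∎

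## 3. Magnifying many balls at once

**Lemma 2.** *For each $\delta>0$ there is $L=L(k,\delta)$ with the following property. Consider finitely many cubes $W\subset2Q$ with disjoint interiors and side lengths $r_W$. Let $B_j$ be finitely many open balls of radii $\ell_j$, such that the balls $2B_j$ are disjoint and each lies in one of the cubes, $W(j)$. Suppose that numbers $a_j$ satisfy*
$$\delta r_{W(j)}\le\ell_j\le a_j\le r_{W(j)}/8,\qquad \sum_j a_j^k\le10^{-k}.$$
*Then there is an $L$-Lipschitz map $\Psi:\mathbb R^k\to\mathbb R^k$, equal to the identity off $4Q$, such that each $\Psi^{-1}(B_j)$ is a ball of radius $a_j$ mapped onto $B_j$ by a homothety.*

The point is that $L$ does not depend on the number or the sizes of the cubes.

*Proof.* If $k=1$, stretch each $B_j$ to length $2a_j$, rescale the rest of $[-4,4]$ uniformly, and take the inverse map. Now let $k\ge2$. Discard the cubes that contain no ball, and let $x_W$ be the centre of $W$.

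*Step 1: a monotone map with large fibres.* Put $v_W=\sum_{W(j)=W}|B(0,5a_j)|$. Let $V$ be the closed ball about $0$ of volume $\sum v_W$. Its radius is at most $1/2$. For $b=(b_W)$ set
$$\phi_b(z)=\max_W\,(z\cdot x_W-b_W),\qquad V_W=\{z\in V:\phi_b(z)=z\cdot x_W-b_W\}.$$
The function $b\mapsto\int_V\phi_b+\sum v_Wb_W$ is unchanged when one constant is added to all $b_W$, and it is coercive on $\{\min b_W=0\}$. It therefore has a minimizer. Its partial derivatives are $v_W-|V_W|$. So at a minimizer $b$, the convex sets $V_W$ have volumes $v_W$.

Let $\phi=\phi_b$ on $V$ and $\phi=+\infty$ elsewhere. Let $z(y)$ minimize $\phi(z)+\frac12|y-z|^2$, and put $P(y)=y-z(y)$. The minimizer is characterized by $P(y)\in\partial\phi(z(y))$. Monotonicity of the subdifferential gives
$$(P(y)-P(y'))\cdot(y-y')\ge|P(y)-P(y')|^2. \tag{1}$$
Thus $P$ is $1$-Lipschitz. Also $|P(y)-y|\le1/2$. Since $x_W\in\partial\phi(z)$ for $z\in V_W$, we have $P=x_W$ on $x_W+V_W$.

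*Step 2: separated points in each fibre.* Fix $W$, write $r=r_W$, and consider only indices with $W(j)=W$. There are at most $C\delta^{-k}$ of them, so $4\sum a_j\le Rr$ for some $R=R(k,\delta)$. We choose points $y_j\in x_W+V_W$ with
$$2a_i+2a_j\le|y_i-y_j|\le Rr\qquad(i\ne j).$$
If $\operatorname{diam}V_W\ge Rr$, place them along a segment of length $Rr$. Otherwise choose them in order of decreasing $a_j$, each outside the balls $B(y_i,4a_i)$ about the earlier points. This is possible because those balls have total volume less than $v_W$. Let $y_W$ be one of the chosen points.

*Step 3: opening the fibres.* Put $\eta=1/(16(R+1))$, and let $\varrho$ be the radial retraction onto $\overline B(0,r/8)$. Fix Lipschitz functions $\gamma,\chi:[0,\infty)\to[0,1]$ such that

- $\gamma=0$ on $[0,1/8]$ and $\gamma=1$ on $[1/4,\infty)$;
- $\chi=1$ on $[0,1/4]$ and $\chi=0$ on $[3/8,\infty)$.

Where $w=P(y)-x_W$ satisfies $|w|<r/2$, define
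$$\Psi_0(y)=x_W+\gamma(|w|/r)\,w+\chi(|w|/r)\,\varrho\big(\eta(y-y_W)\big). \tag{2}$$
Do this for every $W$, and put $\Psi_0=P$ elsewhere. Formula (2) agrees with $P$ when $|w|\ge3r/8$, so $\Psi_0$ is $C$-Lipschitz. Its values lie in $B(x_W,r/2)$, so this ball has the same preimage under $\Psi_0$ as under $P$.

Put $z_j=x_W+\eta(y_j-y_W)$ and $B_j'=B(z_j,\eta a_j)$. The balls $2B_j'$ are disjoint and lie in $B(x_W,r/8)$. For $y\in B(y_j,a_j)$ we have $|w|\le r/8$, and hence
$$\Psi_0(y)=z_j+\eta(y-y_j).$$

Conversely, suppose $\Psi_0(y)\in B_j'$. By (1), the last two terms of (2) have nonnegative inner product, so each has norm less than $r/8$. The bound on the first forces $|w|<r/4$, so $\chi=1$. The bound on the second then shows that $\varrho$ acts as the identity. Thus
$$\Psi_0(y)-z_j=\gamma(|w|/r)\,w+\eta(y-y_j).$$
Since $P(y_j)=x_W$, (1) gives $w\cdot(y-y_j)\ge0$. Therefore $\eta|y-y_j|\le|\Psi_0(y)-z_j|<\eta a_j$. We have shown that $\Psi_0^{-1}(B_j')=B(y_j,a_j)$.

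*Step 4: moving the balls into place.* There is a diffeomorphism of $W$, equal to the identity near $\partial W$, that maps each $B_j'$ onto $B_j$ by a homothety. To construct it, shrink the balls radially, move their centres without collisions (here $k\ge2$), and expand them.

Its Lipschitz constant can be bounded in terms of $k$ and $\delta$. Indeed, rescale $W$ to the unit cube. The ordered configurations of balls of radii at least $\eta\delta$, whose open doubles are disjoint and lie in the cube, form a compact set. A small change of either configuration is absorbed by a diffeomorphism that is $C^1$-close to the identity. So a finite cover of the set of pairs of configurations gives a uniform bound.

Postcompose $\Psi_0$ with these diffeomorphisms. The resulting map equals $P$ outside $\frac52Q$. There replace it by $y-\zeta(y)z(y)$, where $\zeta$ is a cutoff equal to $1$ on $3Q$ and $0$ off $4Q$. These values stay outside $2Q$, so the preimages of the $B_j$ do not change. ∎

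## 4. Deformation on a skeleton

We use triangulations of the following kind. Start with a locally finite tiling of $\mathbb R^k$ by dyadic cubes in which touching cubes have side ratio at most $4$. The open faces of tiles that are minimal under inclusion form a cell decomposition. Triangulate it by coning from the centres of the cells, in order of increasing dimension.

The simplices fall into finitely many similarity classes, depending only on $k$. The number of simplices at a vertex is bounded, and intersecting $k$-simplices have comparable diameters.

For a $k$-simplex $\sigma$, let $\sigma^*$ be the union of the $k$-simplices meeting it. This set contains the $c\operatorname{diam}\sigma$-neighbourhood of $\sigma$, and the sets $\sigma^*$ have bounded overlap. At the barycentre of $\sigma$, centre an open ball $B_\sigma$ of radius $\ell_\sigma$ and a closed cube $Q_\sigma$. We take their sizes to be fixed multiples of $\operatorname{diam}\sigma$ such that
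$$2B_\sigma\subset\sigma,\qquad 4Q_\sigma\subset\tfrac14B_\sigma.$$
For a homotopy $F$, let $|D^\sigma F|$ denote $|DF|$ computed in the metric $dx^2+\ell_\sigma^2dt^2$.

**Lemma 3.** *Assume $P(j)$ for $1\le j<k$. Let $f:\mathbb R^k\to N$ be Lipschitz, let $\lambda>0$, and put*
$$\lambda_\sigma=\big(\lambda^p+\langle Df\rangle_{\sigma^*}^p\big)^{1/p}.$$
*Let $Z$ be a possibly empty union of $k$-simplices such that $|Df|\le\lambda$ on $\sigma^*$ whenever $\sigma$ meets $Z$. Then there is a locally Lipschitz homotopy $F$ rel $Z$, with $F_0=f$, such that for every $k$-simplex $\sigma$,*
$$\langle D^\sigma F\rangle_{\sigma\times I}\le C\lambda_\sigma,\qquad \langle DF_1\rangle_\sigma\le C\lambda_\sigma,\qquad |DF_1|\le C\lambda_\sigma\ \text{ on }(\operatorname{int}\sigma)\setminus Q_\sigma.$$
*In particular $F_1|_{4Q_\sigma}$, rescaled to $4Q$, is $C\ell_\sigma\lambda_\sigma$-admissible.*

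*Proof.* For any simplex $\tau$, let $\lambda_\tau$ be the minimum of $\lambda_\sigma$ over the $k$-simplices $\sigma\supset\tau$. This number does not increase on passing to a face.

*Moving the vertices.* For vertices $a\notin Z$, choose independent vectors $v_a$, each uniformly distributed in a ball about $0$ whose radius is a small fixed multiple of the least diameter of a $k$-simplex at $a$. Put $v_a=0$ for $a\in Z$. Let $\Phi_t$ be affine on simplices with $\Phi_t(a)=a+tv_a$. If the multiple is small enough, then $\Phi_t-\mathrm{id}$ is $\frac12$-Lipschitz and $\Phi_t(\sigma)\subset\sigma^*$. So the homotopy $f\circ\Phi_t$ satisfies the first required estimate.

Put $X_\tau=\lambda_\tau^{-p}\langle|Df|\circ\Phi_1\rangle_\tau^p$. If $\tau$ meets $Z$, then $X_\tau\le1$. Otherwise let $x\in\tau\subset\sigma$. Some barycentric coordinate of $x$ is at least $1/(k+1)$. Hence $\Phi_1(x)$ has a probability density bounded by $C/|\sigma|$ and supported in $\sigma^*$. It follows that $\mathbb EX_\tau\le C$.

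Now fix the vectors $v_a$ one at a time. Only boundedly many $X_\tau$ depend on a given $v_a$. By Markov's inequality, we can choose $v_a$ so that each of their conditional expectations grows by at most a factor $C$. Each $X_\tau$ is affected at most $k+1$ times. Thus we can arrange that $f_0=f\circ\Phi_1$ satisfies
$$\langle D(f_0|_\tau)\rangle_\tau\le C\lambda_\tau$$
for every simplex $\tau$ of positive dimension.

*Extending over prisms.* For $1\le j\le k$, let $\Delta$ be the standard $j$-simplex and put $J=(\Delta\times\{0\})\cup(\partial\Delta\times I)$. Fix a bilipschitz homeomorphism
$$\beta:\Delta\times I\to[-4,4]^j\times I,\qquad \beta(J)=[-1,1]^j\times\{0\}.$$
It exists because both pairs consist of a PL $(j+1)$-ball and a PL $j$-ball in its boundary [RS, Ch. 3]. The set $\beta^{-1}([-1,1]^j\times\{1\})$ is a compact subset of the interior of $\Delta\times\{1\}$. After a radial squeeze fixing $J$, we may assume it lies in any prescribed neighbourhood of the barycentre. For $j=k$, choose this neighbourhood so that each affine identification $\Delta\to\sigma$ maps it into $Q_\sigma$.

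We construct a homotopy of $f_0$ by induction on skeleta, keeping it stationary on vertices and on $Z$. For a $j$-simplex $\tau$ with $j<k$, identified affinely with $\Delta$, we require two bounds. The derivative of the homotopy has $L^p(\Delta\times I)$ norm at most $Cs_\tau$, and the final map is $Cs_\tau$-Lipschitz on $\Delta$, where $s_\tau=\lambda_\tau\operatorname{diam}\tau$.

Let $\tau\not\subset Z$ have dimension $j\le k$. The homotopy is already defined on $J$. There its derivative has $L^p$ norm at most $Cs_\tau$, and it is $Cs_\tau$-Lipschitz on each face of $\partial J=\partial\Delta\times\{1\}$. Transport this map by $\beta$ and extend it radially to $[-4,4]^j$. The result is $Cs_\tau$-admissible.

If $j<k$, fill $[-4,4]^j\times I$ with the deformation given by $P(j)$, and pull back by $\beta$. The top face $\Delta\times\{1\}$ corresponds to the bottom annulus, the sides and the top of the box. On all of these the derivative is at most $Cs_\tau$, so both bounds hold.

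If $j=k$, fill with the stationary homotopy instead. The $L^p$ bounds hold on the prism and on its top face. The pointwise bound on the top face holds outside $\beta^{-1}([-1,1]^k\times\{1\})$, and hence outside $Q_\sigma$.

Concatenating $f\circ\Phi_t$ with this homotopy proves the lemma. ∎

## 5. Proof of $P(k)$

We argue by induction on $k$, so Lemma 3 is available. By Lemma 1 it suffices to prove the following claim, since $A=\max\{C_0,2C_1\}$ then works for every $\lambda$.

**Claim.** *There is $C_1=C_1(k,p)$ with the following property. If, for a given $N$, the conclusion of $P(k)$ holds with a constant $A\ge1$ for all $\lambda\le\Lambda$, then it holds with the constant $C_1+A/2$ for all $\lambda\le2\Lambda$.*

We use four parameters, chosen in this order: a small $\theta\in(0,1)$, a large $K$, a large power of two $m$, and a small dyadic length $h$. The first three will depend only on $k,p$. Constants $C'$ may depend on $k,p,\theta,K,m$, whereas $C$ still depends only on $k,p$. Neither kind depends on $h$, $A$, $N$ or the map.

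Let $f$ be $\lambda$-admissible with $\lambda\le2\Lambda$. Extend it to $\mathbb R^k$ using the nearest-point projection onto $4Q$.

**Step 1: the triangulation.** Let $\Omega$ be the set where the Hardy–Littlewood maximal function of $|Df|^p\mathbf 1_Q$ exceeds $(K\lambda)^p$. Then $|\Omega|\le CK^{-p}$, and $\Omega\subset2Q$ when $K$ is large. Tile $\mathbb R^k$ by the maximal dyadic cubes $W$ satisfying
$$r_W\le\max\{h,\ \operatorname{dist}(W,\mathbb R^k\setminus\Omega)/\sqrt k\}.$$
Every tile has $r_W\ge h$. Call $W$ *big* if $r_W>h$. Big cubes lie in $\Omega$.

By maximality, every point of a tile $W$ lies within $4\sqrt k\,r_W$ of $\mathbb R^k\setminus\Omega$. Hence touching tiles have side ratio at most $4$, and $\langle Df\rangle_{9W}\le CK\lambda$.

Divide each tile into $m^k$ equal cubes and triangulate as in Section 4. Call a $k$-simplex *big* if it lies in a big cube. For $\sigma\subset W$, the radius $\ell_\sigma$ is comparable to $r_W/m$, and $\sigma^*\subset9W$. With $\lambda_\sigma$ as in Lemma 3, bounded overlap gives
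$$\sum_{\sigma\subset W}|\sigma|\lambda_\sigma^p\le C(K\lambda)^p|W|,\qquad\text{and so}\qquad \lambda_\sigma\le CKm^{k/p}\lambda. \tag{3}$$

For big $\sigma\subset W$, put
$$a_\sigma=\frac{\ell_\sigma\lambda_\sigma}{\theta\lambda}\ \ge\ \ell_\sigma.$$
By (3) and Hölder's inequality,
$$\sum_{\sigma\text{ big}}a_\sigma^k\le C\theta^{-k}K^k|\Omega|\le C\theta^{-k}K^{k-p},\qquad a_\sigma\le C\theta^{-1}Km^{k/p-1}r_W.$$
Since $p>k$, we can choose $K$ so that the sum is at most $10^{-k}$, and then $m$ so that $a_\sigma\le r_W/8$. Lemma 2 gives a $C'$-Lipschitz map $\Psi$, equal to the identity off $4Q$, with
$$|D\Psi|=\frac{\ell_\sigma}{a_\sigma}=\frac{\theta\lambda}{\lambda_\sigma}\quad\text{on }\Psi^{-1}(B_\sigma),\quad\text{for every big }\sigma. \tag{4}$$

**Step 2: local deformations.** Let $Z$ be the union of the $k$-simplices not contained in $3Q$. For small $h$ it satisfies the hypothesis of Lemma 3, and all $\ell_\sigma$ are at most $1$. That lemma and (3) give a deformation $F$ of $f$ with $\langle DF\rangle_{4Q\times I}\le C'\lambda$.

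If $\sigma\subset3Q$ is not big, then $C\ell_\sigma\lambda_\sigma\le C'h\lambda$. Choose $h$ so that this is at most $\lambda_0$, and apply Lemma 1 to $F_1$ in all these cubes $4Q_\sigma$. This gives a deformation $F'$ of $F_1$ with $\langle DF'\rangle_{4Q\times I}\le C'\lambda$. Its final map $\hat f$ satisfies
$$|D\hat f|\le C'\lambda\ \text{ off }\ S:=\bigcup_{\sigma\text{ big}}4Q_\sigma,\qquad \langle D\hat f\rangle_\sigma\le C'\lambda\ \text{ for all }\sigma. \tag{5}$$

If $\sigma$ is big, then $\hat f=F_1$ on $\sigma$. Also $C\ell_\sigma\lambda_\sigma=C\theta\lambda a_\sigma\le\Lambda$, provided $C\theta\le1/2$. So the hypothesis of the Claim applies in each big $4Q_\sigma$. We obtain a Lipschitz homotopy $G$ with $G_0=\hat f$, stationary off $S$, such that for big $\sigma$,
$$|DG_1|\le CA\lambda_\sigma\ \text{ on }B_\sigma,\qquad \langle D^\sigma G\rangle_{4Q_\sigma\times I}\le CA\lambda_\sigma. \tag{6}$$

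**Step 3: a random shift.** The Jacobian of $\Psi$ may vanish, so we control $L^p$ norms of compositions by averaging. Fix a $4$-Lipschitz cutoff $\xi$ equal to $1$ on $B(0,1/2)$ and $0$ off $B(0,3/4)$. Let $v$ be uniformly distributed in $B(0,1/8)$. On each big ball $B_\sigma$, with centre $x_\sigma$, define
$$T_v(x)=x+\ell_\sigma\,\xi\big((x-x_\sigma)/\ell_\sigma\big)\,v,$$
and put $T_v=\mathrm{id}$ elsewhere. Then $T_v$ is $2$-bilipschitz and preserves each $B_\sigma$.

If $T_v(x)\in4Q_\sigma$ with $\sigma$ big, then $x\in\frac12B_\sigma$ and $T_v(x)=x+\ell_\sigma v$. Hence, for every Borel function $u\ge0$ and every $x$ in a big ball $B_\sigma$,
$$\mathbb E\,(u^p\mathbf 1_S)(T_vx)\le C\langle u\rangle_{4Q_\sigma}^p. \tag{7}$$
The left side vanishes for all other $x$.

**Step 4: the deformation.** Put $\Psi_t=(1-t)\,\mathrm{id}+t\Psi$. After $F$ and $F'$, perform in order the three homotopies
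$$H^1_t=\hat f\circ T_{tv},\qquad H^2_t=\hat f\circ T_v\circ\Psi_t,\qquad H^3_t=G_t\circ T_v\circ\Psi.$$
They are Lipschitz and stationary on $\partial(4Q)$. The averages below are over $4Q\times I$.

By (5) and a bilipschitz change of variables, $\langle DH^1\rangle\le C'\lambda$. We have $|DH^2|(y,t)\le C'|D\hat f|(T_v\Psi_ty)$, so (5) and (7) give $\mathbb E\langle DH^2\rangle^p\le(C'\lambda)^p$.

If $T_v\Psi(y)\notin S$, then $|DH^3|(y,t)\le C'\lambda$ by (5). If $T_v\Psi(y)\in4Q_\sigma$ with $\sigma$ big, then $\Psi(y)\in B_\sigma$. We use (4) in the space directions and $\ell_\sigma\le\ell_\sigma/a_\sigma$ in the time direction to get
$$|DH^3|(y,t)\le\frac{2\theta\lambda}{\lambda_\sigma}|D^\sigma G|(T_v\Psi y,t),\qquad |DH^3_1|(y)\le\frac{2\theta\lambda}{\lambda_\sigma}|DG_1|(T_v\Psi y).$$
Apply (7) for each $t$, and then (6). This gives
$$\mathbb E\langle DH^3\rangle^p\le(C'\lambda+C\theta A\lambda)^p,\qquad \operatorname{Lip}H^3_1\le C'\lambda+C\theta A\lambda\quad\text{for every }v.$$

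Choose $v$ for which $\langle DH^2\rangle^p+\langle DH^3\rangle^p$ is at most its expectation. The concatenation of the five homotopies is a deformation of $f$ of cost at most
$$(C'+C\theta A)\lambda.$$
The constants multiplying $\theta$, here and in Step 2, depend only on $k,p$. We may therefore fix $\theta$ at the outset so that $C\theta\le1/2$ in both places. Then $K$, $m$ and $C'$ depend only on $k,p$. This proves the Claim, $P(k)$, and Theorem B. ∎

## 6. From Sobolev maps to an entire Lipschitz map

**Proposition 4.** *Suppose $M$ is $p$-elliptic with $p>n$. Then there is a Lipschitz map $g:\mathbb R^n\to M$ such that:*

- *(a) $\lim_{R\to\infty}R^{-n}\int_{B(0,R)}g^*\omega$ exists and is positive;*
- *(b) for every smooth closed $1$-form $\alpha$ on $M$, each primitive of $g^*\alpha$ has the form $L_\alpha(x)+o(|x|)$ as $|x|\to\infty$, with $L_\alpha$ linear.*

*Proof.* Since $p>n$, mollification followed by projection approximates $W^{1,p}$ maps into $M$ by smooth maps in norm. So we may assume that the $f_i$ are Lipschitz. Write $f=f_i$ and $\lambda=\langle Df\rangle_Q$. Then $\int_Qf^*\omega\ge c_0\lambda^n$, with $c_0>0$ independent of $i$. Extend $f$ to $\mathbb R^n$ by reflections.

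Apply Lemma 3, with $k=n$ and $Z=\emptyset$, to the uniform dyadic tiling of side $h$. We have $\sum_{\sigma\subset Q}|\sigma|\lambda_\sigma^p\le C\lambda^p$. Hence
$$\langle DF_1\rangle_Q+\langle D_xF\rangle_{Q\times I}\le C\lambda,\qquad \langle\partial_tF\rangle_{Q\times I}\le Ch\lambda.$$

Let $\psi:Q\to[0,1]$ be smooth with compact support in the interior of $Q$. By Stokes' theorem,
$$\int_Q\psi\,(F_1^*\omega-f^*\omega)=\pm\int_{Q\times I}d\psi\wedge F^*\omega.$$
The last integrand is bounded by $C|d\psi|\,|\partial_tF|\,|D_xF|^{n-1}$. Hölder's inequality therefore gives
$$\Big|\int_QF_1^*\omega-\int_Qf^*\omega\Big|\le C\Big(|\{\psi\ne1\}|^{1-n/p}+h\|d\psi\|_\infty\Big)\lambda^n.$$
Choose $\psi$ and then $h$, both independent of $i$, so that the right side is at most $c_0\lambda^n/2$.

Now apply $P(n)$ in each $4Q_\sigma\subset Q$. This does not change the integral of the pullback of $\omega$, and it produces a map with Lipschitz constant at most $Ch^{-n/p}\lambda$. Rescale the domain and extend by nearest-point projection. We obtain integers $R_i\to\infty$, a constant $c_1>0$, and $1$-Lipschitz maps $g_i:\mathbb R^n\to M$ with
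$$\int_{R_iQ}g_i^*\omega\ge c_1|R_iQ|.$$

The space $\mathcal L$ of $1$-Lipschitz maps $\mathbb R^n\to M$ is compact and metrizable under locally uniform convergence. The group $\mathbb Z^n$ acts on it by translations. Fix closed forms $\alpha_1,\dots,\alpha_q$ representing a basis of $H^1(M;\mathbb R)$. By weak continuity of minors, the integrals over $[0,1]^n$ of $g^*\omega$ and of the coefficients of $g^*\alpha_l$ are continuous functions of $g\in\mathcal L$.

Average the Dirac masses at the translates of $g_i$ by $\mathbb Z^n\cap[-R_i,R_i)^n$. Any weak limit $\mu$ of these averages is an invariant probability measure, and
$$\int_{\mathcal L}\Big(\int_{[0,1]^n}g^*\omega\Big)\,d\mu(g)\ge c_1.$$

We use the Wiener–Tempelman ergodic theorem [Kr, §6.2]. It states that, for a convex body $U\ni0$, the averages of an integrable function over $RU\cap\mathbb Z^n$ converge a.e. to its conditional expectation on the invariant sets. Apply it to the functions above, with $U$ the unit ball or a rational box containing $0$. We find $g$ satisfying (a) such that, for each $l$, the averages of $g^*\alpha_l$ over $RU$ converge to a covector $L_l$ independent of the box $U$. By inclusion–exclusion, the same holds for all rational boxes.

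Let $du=g^*\alpha_l$. The gradients of $u(R\,\cdot)/R$ are uniformly bounded and converge weakly to $L_l$. By Arzelà–Ascoli, $u(R\,\cdot)/R\to L_l$ locally uniformly. Exact forms on $M$ contribute bounded primitives, so (b) follows. ∎

## 7. Proof of Theorem A

### Part 1

Proposition 4 settles the $p$-elliptic case. Now let $f:\mathbb R^n\to M$ be nonconstant and quasiregular. Suppose first that $H^l(M;\mathbb R)\ne0$ for some $0<l<n$. Under this assumption we use three known results.

**(i)** (Prywes [P, §2].) There are $b>1$ and $C<\infty$ such that, for every ball $B$,
$$\Big(\frac1{|B|}\int_BJ_f^b\Big)^{1/b}\le\frac C{|2B|}\int_{2B}J_f.$$

**(ii)** (Bonk–Heinonen [BH, Theorem 1.11].) $\int_{\mathbb R^n}J_f=\infty$.

**(iii)** (Rickman [R, Lemma 5.1]; see [P, §3].) If $\nu$ is a locally finite, absolutely continuous measure on $\mathbb R^n$ of infinite mass, then there are balls $B_i$ with $\nu(B_i)\to\infty$ and $\nu(2B_i)\le C(n)\nu(B_i)$.

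By (ii), we may apply (iii) to $\nu=J_f\,dx$. Let $f_i:Q\to M$ be the composition of a fixed orientation-preserving bilipschitz map of $Q$ onto the unit ball, the homothety onto $B_i$, and $f$. The distortion inequality and (i) give
$$\|Df_i\|_{L^{nb}(Q)}^n\le C\nu(2B_i)\le C\nu(B_i)=C\int_Qf_i^*\omega,$$
with constants independent of $i$. The last integral tends to infinity, and by Hölder's inequality so does the norm. Thus $M$ is $nb$-elliptic, and it is elliptic by Proposition 4.

The map $f$ lifts to every finite cover of $M$, and ellipticity descends from covers. So it remains to treat the case in which every finite cover of $M$ is a rational homology sphere.

By the theorems of Varopoulos [VSC] and Gromov [G1], $\pi_1(M)$ is virtually nilpotent. If it were infinite, some finite cover would have positive first Betti number. Hence the universal cover $\widetilde M$ is a closed, simply connected rational homology sphere. The rational Hurewicz theorem gives a smooth map $S^n\to\widetilde M$ of positive degree. Choose a smooth map $T^n\to S^n$ of degree one. The periodic map
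$$\mathbb R^n\to T^n\to S^n\to\widetilde M\to M$$
shows that $M$ is elliptic.

### Part 2

An elliptic manifold has virtually abelian fundamental group [MP], with growth of order at most $n$ [G2, 2.42]. So part 2 follows from part 1.

### Part 3

Let $\phi:M\to X$ be the given map, which we may take to be smooth. Finite covers of elliptic manifolds are elliptic. After passing to finite covers of $X$ and $M$, we may therefore assume that $\pi_1(X)=\mathbb Z^j$. Choose a smooth map $\rho:X\to T^j$ inducing an isomorphism on $\pi_1$. Its lift $\tilde\rho:\widetilde X\to\mathbb R^j$ is proper.

Since $M$ is elliptic, it is $p$-elliptic for every $p$. Take $g$ from Proposition 4, and let $\tilde g:\mathbb R^n\to\widetilde X$ be a lift of $\phi\circ g$. By (b), there is a linear map $L:\mathbb R^n\to\mathbb R^j$ with
$$u(x):=\tilde\rho(\tilde g(x))=Lx+o(|x|).$$

We claim that $L$ is onto. Otherwise $\xi\circ L=0$ for some nonzero covector $\xi$. Regard $\xi$ as a $1$-form on $T^j$ and put $\alpha=(\rho\circ\phi)^*\xi$. The finite-index hypothesis gives $[\alpha]\ne0$ in $H^1(M;\mathbb R)$. By Poincaré duality, $\omega=\alpha\wedge\beta+d\gamma$ for some smooth forms $\beta,\gamma$ with $\beta$ closed. Now $g^*\alpha=d(\xi\circ u)$ and $\xi\circ u=o(|x|)$. So Stokes' theorem gives
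$$\int_{B(0,R)}g^*\omega=\int_{\partial B(0,R)}\big((\xi\circ u)\,g^*\beta+g^*\gamma\big)=o(R^n).$$
This contradicts (a).

Let $L^+$ be a linear right inverse of $L$, and put $s=\tilde g\circ L^+:\mathbb R^j\to\widetilde X$. Then $\tilde\rho(s(x))=x+o(|x|)$. Thus $s$ is proper, and $\tilde\rho\circ s$ is properly homotopic to the identity. Both $s$ and $\tilde\rho$ are proper maps between connected orientable $j$-manifolds, so $\deg s=\pm1$.

For every $a\in H_c^*(\widetilde X;\mathbb Z)$ we then have
$$s_*\big(s^*a\frown[\mathbb R^j]\big)=\pm\,a\frown[\widetilde X].$$
By Poincaré duality, $s$ is surjective on integral homology. Hence $\widetilde X$ is acyclic. Being simply connected, it is contractible. Taking $X=M$ gives the last assertion of part 3. ∎
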